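# The Minimax Rate for Testing Utility Maximization

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines, up to a logarithmic factor, how much data is needed to reject utility maximization when Slutsky symmetry fails. Demand for $d\ge2$ goods and a numeraire is observed with noise at random budgets, and the null hypothesis contains every rational demand function. Against alternatives of smoothness $s\ge3$, the smallest detectable asymmetry is of order $n^{-2(s-1)/((d+8)s-2)}$. This is polynomially slower than the rate at which the Slutsky matrix of the alternative can be estimated. Even a completely known alternative with asymmetry $\rho$ requires about $\rho^{-(d+8)/2}$ observations, which is $\rho^{-5}$ with three commodities. The lower bound rests on a random rational consumer whose expected demand is exactly the irrational alternative. The upper bound is attained by a test that controls size in finite samples.

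## 1 Introduction

Utility maximization restricts the shape of demand: a smooth demand system is rational when its Slutsky matrix is symmetric and negative semidefinite, and only then (Hurwicz and Uzawa, 1971). Fang and Seo (2021) use the fact that such matrices form a convex cone, and test rationality by projecting an estimated Slutsky matrix onto it. Their test has power at the rate of estimation. Its size is controlled provided the matrix can also be estimated under the null, which requires smoothness that consumer theory does not supply. In this paper, we ask what can be achieved by a test of utility maximization itself.

To fix ideas, consider the model
$$Q=g(Z)+\text{error},\qquad E[Q\mid Z]=g(Z),\tag{1}$$
where $Q\in\mathbf R^d$ lists quantities and $Z$ consists of prices $p$ and income $y$, in units of a numeraire. The Slutsky matrix is
$$S(g)=\partial_pg+(\partial_yg)\,g^\top .\tag{2}$$
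Suppose that $g$ is a smooth perturbation of a rational demand, that the asymmetry of $S(g)$ is of order $\rho$, and that the econometrician knows this alternative and the law of $Z$. If the null were convex in $g$, a separating hyperplane would detect an alternative at distance $\rho$ from about $\rho^{-2}$ observations. We show that about $\rho^{-(d+8)/2}$ observations are necessary and sufficient. Convexity of the restriction on $S(g)$ does not help, because $S$ is nonlinear.

The exponent has a simple explanation. An asymmetry $\rho$ produces revealed preference cycles with about $1/\rho$ links. To break them all, a rational demand must differ from $g$ by $\rho$ on a fraction $\rho$ of the budgets, so its squared distance from $g$ is at least of order $\rho^3$. The weak axiom forces each discrepancy to persist over a cell of width $\rho$ in prices and $\rho^2$ in income. Finding a signal of energy $\rho^3$ among $N=\rho^{-(d+2)}$ cells takes $\sqrt N/\rho^3$ observations. The main work is to show that rational consumers can in fact hide this well.

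Three consequences deserve emphasis. First, testing rationality is harder than estimating the alternative, and the rate remains slower than $n^{-2/(d+8)}$ however smooth the alternative is. Second, any test that detects asymmetry at a polynomially faster rate has asymptotic size one over the class of rational consumers. Third, the difficulty comes from symmetry, that is, from transitivity. With three commodities, a known violation of negativity can be detected at rate $n^{-1/2}$, and a known violation of symmetry only at about $n^{-1/5}$.

Nonparametric tests of Slutsky symmetry for smooth demands were developed by Lewbel (1995) and Haag, Hoderlein and Pendakur (2009). The power of revealed preference tests has been studied since Bronars (1987); see Gauthier, Malhotra and Troccoli Moretti (2022) for power against Slutsky asymmetry. Kono (2025) and Gunsilius and Sithole (2025) ask whether symmetry has observable content under nonseparable heterogeneity, which is a question of identification. In the minimax literature, Juditsky and Nemirovski (2002) showed that testing positivity, monotonicity or convexity is as hard as estimation up to logarithms, and Breunig and Chen (2024) study adaptive tests of equality and polyhedral restrictions. We know of no earlier matching upper and lower bounds for testing rationality.

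Several ideas in our proofs have a history. The link between asymmetry and cycles is due to Ville and was developed by Shafer (1977), Hurwicz and Richter (1979), and Jerison and Jerison (1992). That averaging destroys rationality is familiar from Sonnenschein (1973). Our construction borrows iterated oscillations from Nash (1954) and random nested partitions from Bartal (1996). The second moment bound and the quadratic statistic are standard (Ingster and Suslina, 2003).

Section 2 describes the model, Section 3 states the results, and Section 4 concludes. All proofs are in the appendices.

## 2 The Setup

Fix $d\ge2$, a compact box $\mathcal Z\subset(0,\infty)^{d+1}$ of budgets $z=(p,y)$, and a box $\mathcal Z_0$ of positive volume in its interior. We observe $n$ independent copies of $(Q,Z)$ with law $P$, and write $g_P=E_P[Q\mid Z=\cdot\,]$. The model $\mathbf P$ consists of the laws satisfying the following condition, for a fixed large constant $B$.

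**Assumption 2.1.** (i) $Z$ has a density on $\mathcal Z$ with values in $[1/B,B]$; (ii) $Q\ge0$ and $p\cdot Q\le y$ when $Z=(p,y)$.

A Borel function $g$ is *rational* if there is a locally nonsatiated utility on $\mathbf R^{d+1}_+$ that is maximized, on the budget set of each $z\in\mathcal Z$, by the bundle $(g(z),\,y-p\cdot g(z))$. The null hypothesis $\mathbf P_0$ consists of the $P\in\mathbf P$ for which $g_P$ has a rational version. We call $P$ *nondegenerate* if $\operatorname{Var}_P(Q\mid Z)\ge B^{-1}I$.

We measure violations by
$$\phi(g)=\tfrac12\|S(g)-S(g)^\top\|_{L^2(\mathcal Z_0)}.$$
This is at most the distance from $S(g)$ to the cone of symmetric negative semidefinite matrices used by Aguiar and Serrano (2017) and Fang and Seo (2021). The two are equal when negativity holds. With $\|\cdot\|_{C^s}$ the Hölder norm on $\mathcal Z$, the alternatives are
$$\mathbf P_1(\Delta)=\{P\in\mathbf P:\ \|g_P\|_{C^s}\le B,\ \phi(g_P)\ge\Delta\}.$$

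Our lower bounds hold near every reference consumer of the following kind.

**Assumption 2.2.** The demand $g_0$ is given by $g_0(p,e(p,u))=\nabla_pe(p,u)$, where the expenditure function $e$ is $C^\infty$ on $(0,\infty)^d\times\mathbf R$ and satisfies: (i) $e_u>0$ and $e(p,\mathbf R)=(0,\infty)$; (ii) $\nabla_p^2e$ is negative definite; (iii) $\nabla_pe>0$ and $p\cdot\nabla_pe<e$.

Cobb–Douglas and CES preferences are examples.

Throughout, $\alpha\in(0,1/2)$ is fixed. The constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, may depend on $d,\mathcal Z,\mathcal Z_0,B,s,\alpha$ and $e$. For a set, $|\cdot|$ denotes Lebesgue measure.

## 3 The Limits of Inference

### 3.1 The General Results

Let $\Delta_n^*$ be the infimum of the $\Delta$ for which some test has size at most $\alpha$ on $\mathbf P_0$ and power at least $1-\alpha$ on $\mathbf P_1(\Delta)$.

**Theorem 3.1.** *Let $s\ge3$ and let $B$ be large enough. Then, for all large $n$,*
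$$c\,(n\log^2n)^{-\nu}\le\Delta_n^*\le C\,n^{-\nu},\qquad \nu=\frac{2(s-1)}{(d+8)s-2}.$$

Under the alternative, $S(g_P)$ can be estimated at the faster rate $n^{-(s-1)/(2s+d+1)}$ (Stone, 1982). As $s\to\infty$, that exponent tends to $1/2$, while $\nu$ tends to $2/(d+8)$. The next theorem shows that this ceiling applies in every direction that breaks symmetry.

**Theorem 3.2.** *Let Assumption 2.2 hold and let $b:\mathbf R^{d+1}\to\mathbf R^d$ have finite $C^2$ norm. Suppose that $\frac{d}{d\rho}S(g_0+\rho b)|_{\rho=0}$ is asymmetric at some interior point of $\mathcal Z$. Let $P_\rho\in\mathbf P$ be nondegenerate with demand $g_0+\rho b$. Let $n^*(\rho)$ be the smallest sample size at which a test of level $\alpha$ on $\mathbf P_0$ has power $1-\alpha$ at $P_\rho$. Then, for small $\rho$, with constants that also depend on $b$,*
$$\frac{c\,\rho^{-(d+8)/2}}{\log^2(1/\rho)}\le n^*(\rho)\le C\rho^{-(d+8)/2}.$$

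Both lower bounds follow from one inequality.

**Theorem 3.3.** *Let Assumption 2.2 hold and $0<\kappa\le A\le c$. Let $b\in C^2(\mathbf R^{d+1};\mathbf R^d)$ satisfy $|b|\le\kappa$, $|Db|\le A$ and $|D^2b|\le B$. If $P_1\in\mathbf P$ is nondegenerate with demand $g_0+b$, then every test $\psi$ based on $n$ observations satisfies*
$$E_{P_1}\psi\le\sup_{P\in\mathbf P_0}E_P\psi+C\,nA\,\kappa^{(d+6)/2}\log^2(1/\kappa).$$
*The supremum may be restricted to laws that give $Z$ the same distribution as $P_1$ does, and whose demand is $C^\infty$ with a negative definite Slutsky matrix.*

In particular, suppose $\rho_n=o((n\log^2n)^{-2/(d+8)})$. Any sequence of tests whose power at $P_{\rho_n}$ tends to one has size on $\mathbf P_0$ tending to one. This does not contradict the validity results of Fang and Seo (2021), which concern null families on which the Slutsky matrix is uniformly estimable. It shows that such a restriction cannot be removed.

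### 3.2 An Optimal Test

Let $f$ be a candidate demand with $\|f\|_{C^2}\lesssim1$, and let $h>0$ be small. Divide price space into cubes of side $h$. Over a cube with center $\bar p$, cut along the compensated budget planes
$$y=kh^2+f(\bar p,kh^2)\cdot(p-\bar p),\qquad k\in\mathbf Z,\quad(\bar p,kh^2)\in\mathcal Z .$$
Consecutive planes are $h^2(1+O(h))$ apart. A *cell* is a region $V\subset\mathcal Z$ between two consecutive planes, and $p_V$ is the center of its cube. The cells are disjoint, have volume $\asymp h^{d+2}$, and cover all points of $\mathcal Z$ at distance at least $Ch$ from its boundary. Define
$$\xi_V=1\{Z\in V\}\Big(Q-f(Z),\ (Q-f(Z))\cdot\frac{p-p_V}{h}\Big),\qquad m_V=E_P\xi_V,\qquad \mathcal E=h^{-(d+2)}\sum_V|m_V|^2 .$$
The next lemma says that these moments separate an irrational candidate from every rational consumer.

**Lemma 3.1.** *Let $s\ge3$. There are $c_1,c_2>0$ with the following property for small $\Delta$. If $P\in\mathbf P_0$, $\|f\|_{C^s}\le B$, $\phi(f)\ge\Delta/2$ and $h=c_1\Delta^{s/(s-1)}$, then*
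$$\mathcal E\ge\tau\equiv c_2\Delta^{(3s-1)/(s-1)}.$$

Set $\Delta=Cn^{-\nu}$, take $h$ and $\tau$ from the lemma, and split the sample into three equal parts.

**Step 1:** On the first part, estimate $g_P$ by truncated least squares over piecewise polynomials. Let $f$ be the $L^2$ projection of the estimate onto $\{\|g\|_{C^s}\le B\}$.

**Step 2:** Compute the averages $\bar\xi_V$ and $\bar\xi_V'$ of $\xi_V$ on the other two parts, and set $T=h^{-(d+2)}\sum_V\bar\xi_V\cdot\bar\xi_V'$.

**Step 3:** Reject rationality when $\phi(f)\ge\Delta/2$ and $T\le\tau/2$.

The test thus rejects when the estimated Slutsky matrix is asymmetric and the estimate also fits the data on thin cells along compensated budget planes. The second requirement is what secures validity.

### 3.3 Negativity and Income Effects

Violations of negativity are much easier to detect.

**Proposition 3.1.** *Suppose the density of $Z$ is known. Let $P_1\in\mathbf P$ have demand $f$, where $\|f\|_{C^2}\le B$ and $v^\top S(f)v\ge\rho$ on $\mathcal Z_0$ for a unit vector $v$ and a small $\rho>0$. Then some test has level $\alpha$ and power $1-\alpha$ at $P_1$ once $n\ge C(\rho^{-2}+\rho^{-(d+6)/4})$.*

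The consumers constructed for Theorem 3.3 have income effects that are not bounded uniformly in $\kappa$. Excluding such consumers does not restore the parametric rate.

**Proposition 3.2.** *Let Assumption 2.2 hold and $\epsilon>0$. There is a smooth direction $b$ as in Theorem 3.2 such that, for small $\rho$ and every test $\psi$,*
$$E_{P_\rho}\psi\le\sup\{E_P\psi:\ P\in\mathbf P_0,\ \|g_P-g_0\|_{C^1}\le\epsilon\}+C_\epsilon\,n\rho^{5/2}.$$

Hence no rate faster than $n^{-2/5}$ is attainable in this direction, even if all goods are assumed normal and demand is assumed uniformly Lipschitz.

## 4 Conclusion

We have found the optimal rate for testing utility maximization against Slutsky asymmetry, both over smoothness classes and against individual alternatives. Faster rates require assumptions beyond rationality. Our upper and lower bounds differ by a squared logarithm in the sample size, and we have not closed this gap. The lower bounds use the fact that the error distribution in (1) is unknown, and the constants of the test depend on $B$ and $s$.

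## Appendix A: Proofs of Main Results

We begin with two facts.

*Revealed preference.* Given $g$, write
$$z\prec z'\quad\text{if}\quad y'>y+g(z)\cdot(p'-p).\tag{A.1}$$
This says that the bundle chosen at $z$ costs less than $y'$ at prices $p'$. If $g$ is rational, local nonsatiation makes utility strictly higher at $z'$, so $\prec$ has no cycles.

*The statistic.* Fix $f$. The vector $h^{-(d+2)/2}(\xi_V)_V$ has $O(h^{-(d+2)})$ coordinates. Its second moment matrix is block diagonal with bounded norm. Therefore $ET=\mathcal E$ and $\operatorname{Var}T\lesssim\mathcal E/n+h^{-(d+2)}/n^2$. If $n\tau h^{(d+2)/2}$ exceeds a large constant, Chebyshev's inequality gives
$$P(T\le\tau/2)\le\alpha\ \text{ if }\mathcal E\ge\tau,\qquad P(T>\tau/2)\le\alpha/2\ \text{ if }\mathcal E\le\tau/4.\tag{A.2}$$
Also $\mathcal E\lesssim\|g_P-f\|_2^2$ by the Cauchy–Schwarz inequality.

**Proof of Lemma 3.1:** Some entry $\omega$ of $S(f)-S(f)^\top$ satisfies $\|\omega\|_{L^2(\mathcal Z_0)}\gtrsim\Delta$ and $\|\omega\|_{C^{s-1}}\lesssim1$. Cover $\mathcal Z_0$ by grid cubes of side $r_1$. Let $M_i$ be the supremum of $|\omega|$ on cube $i$, and keep the cubes with $M_i\ge c\Delta$. For small $c$, these satisfy $\sum_iM_i^2r_1^{d+1}\gtrsim\Delta^2$.

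Take $r_1$ to be a small multiple of $\Delta^{1/(s-1)}$. On each retained cube, $\omega$ is then within $M_i/10$ of its Taylor polynomial. By Markov's inequality for polynomials, $|\omega|\ge M_i/2$ on a ball of radius $2r$ inside the cube, where $r$ is a fixed small multiple of $r_1$.

Apply Lemmas B.1 and B.2 to the concentric ball of radius $r$, with $J=cM_ir$. This is allowed because $h$ is a small multiple of $\Delta r$. The cells in cube $i$ contribute at least a multiple of $J^2M_ir^{d+1}$ to $\mathcal E$. Hence
$$\mathcal E\gtrsim r^2\sum_iM_i^3r^{d+1}\gtrsim\Delta^3r^2\asymp\Delta^{(3s-1)/(s-1)}.\qquad\blacksquare$$

**Proof of Theorem 3.1:** Consider the test of Section 3.2. Since $n\tau h^{(d+2)/2}\asymp n\Delta^{1/\nu}$, result (A.2) applies when $\Delta=Cn^{-\nu}$ with $C$ large. Conditioning on $f$ and using Lemma 3.1 shows that the size is at most $\alpha$.

For power, we use Theorem 11.3 of Györfi et al. (2002). For bounded responses, truncated least squares on a $k$-dimensional space has squared $L^2(P)$ risk at most $Ck\log n/n$ plus eight times the squared approximation error. Piecewise polynomials have approximation error $O(k^{-s/(d+1)})$, and projection onto the Hölder ball does not increase the $L^2$ error. Thus, uniformly on $\mathbf P_1(\Delta)$,
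$$\|f-g_P\|_2^2=O_P\big((\log n/n)^{2s/(2s+d+1)}\big)=o_P(\tau).$$
The last step amounts to $(d+2)s^2-3(d+1)s+d+1>0$, which holds for $s\ge3$. It follows that $\mathcal E=o_P(\tau)$. By interpolation between $L^2$ and $C^s$, and because $\tau\lesssim\Delta^{2s/(s-1)}$,
$$|\phi(f)-\phi(g_P)|\lesssim\|f-g_P\|_2^{1-1/s}=o_P(\Delta).$$
By (A.2), the power is at least $1-\alpha$ for large $n$.

For the lower bound, let $g_0$ be Cobb–Douglas and let $b=(cr^s\sin(p_2/r),0,\dots,0)^\top$. The $(1,2)$ entry of $S-S^\top$ at $g_0+b$ is $cr^{s-1}\cos(p_2/r)+O(r^s)$, so $\phi(g_0+b)\asymp r^{s-1}$. Let $Z$ be uniform, and let the error be independent and uniform on a small ball. For large $B$, the resulting law is nondegenerate and lies in $\mathbf P_1(c'r^{s-1})$.

By Theorem 3.3 with $\kappa=cr^s$ and $A=cr^{s-1}$, power exceeds size by at most $Cnr^{((d+8)s-2)/2}\log^2(1/r)$. This is less than $1-2\alpha$ when $r^{s-1}$ is a small multiple of $(n\log^2n)^{-\nu}$. $\blacksquare$

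**Proof of Theorem 3.2:** The lower bound is Theorem 3.3 with $\kappa=A=C\rho$. For the upper bound, let $f=g_0+\rho b$. Some entry of $S(f)-S(f)^\top$ is at least $c\rho$ on a fixed ball. Apply Lemmas B.1 and B.2 with $J\asymp h\asymp\rho$. They give $\mathcal E\ge\tau\asymp\rho^3$ on $\mathbf P_0$, whereas $\mathcal E=0$ under $P_\rho$. Reject when $T\le\tau/2$ and use (A.2). $\blacksquare$

**Proof of Theorem 3.3:** We construct a random rational demand with mean $g_0+b$ in four steps. The fifth step bounds the chi-squared distance.

*Step 1: Reduce to a problem about slope fields.*

For an $\mathbf R^d$-valued field $\sigma(p,u)$, define $S(\sigma)$ by (2) with $u$ in place of $y$. Call $\sigma$ *integrable* if it is smooth and $S(\sigma)$ is symmetric. By the Frobenius theorem, each point then lies on a unique *leaf*, the graph of a solution of $\nabla u=\sigma(p,u)$. The Hessian of a leaf is $S(\sigma)$. If $W$ is smooth and $W_u>0$, then $-\nabla_pW/W_u$ is integrable, and its leaves are the level sets of $W$.

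Let $F(p,u)$ be smooth with $F_u>0$, and set $\tilde\sigma(p,F(p,u))=\nabla_pF+F_u\sigma$. The chain rule gives
$$S(\tilde\sigma)=\nabla_p^2F+(\nabla_pF_u)\sigma^\top+\sigma(\nabla_pF_u)^\top+F_{uu}\sigma\sigma^\top+F_uS(\sigma).\tag{A.3}$$
So the map $\sigma\mapsto\tilde\sigma$ is affine and preserves integrability.

Let $\mathcal P$ be the price box of $\mathcal Z$. Choose a compact interval $I$ whose interior contains every $u$ with $(p,e(p,u))\in\mathcal Z$ for some $p$. Let $\Omega_1=\mathcal P\times I$, and let $\Omega\subset(0,\infty)^d\times\mathbf R$ be a compact box containing $\Omega_1$ in its interior. Associate with a field $\gamma$ the demand
$$g(p,e(p,u))=\nabla_pe+e_u\gamma .$$
The demand $g_0+b$ corresponds to $\gamma_1=b(p,e)/e_u$. On $\Omega$ we have $|\gamma_1|\lesssim\kappa$, $|D\gamma_1|\lesssim A$ and $|D^2\gamma_1|\lesssim1$.

We claim that there is $\epsilon_0>0$ such that $g$ is rational whenever $\gamma$ is integrable near $\Omega_1$ and $|\gamma|+|S(\gamma)|\le\epsilon_0$. For small $\epsilon_0$, all quantities demanded are positive, and $S(g)$ is negative definite by (A.3). The leaves of $g$ that meet $\mathcal Z$ extend over all of $\mathcal P$. They form a continuous, strictly increasing family of concave functions $e_\lambda(p)$, indexed by their height at a base price. Extend the family to all $\lambda\in\mathbf R$ by translating its two extreme members vertically. Define $v$ by $e_{v(p,y)}(p)=y$, and put
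$$U(q,q_0)=\min_{p\in\mathcal P}v(p,\,p\cdot q+q_0).$$
This utility is strictly increasing in $q_0$, and is at most $v(z)$ on the budget set of $z$. With $\lambda=v(z)$, concavity gives $y+g(z)\cdot(p'-p)\ge e_\lambda(p')$ for all $p'\in\mathcal P$. Hence the bundle chosen at $z$ attains $v(z)$, which proves the claim.

*Step 2: Construct a random lexicographic ranking of budgets.*

Let $K=\lceil\log_4(1/A)\rceil$. For $0\le k\le K$, set
$$\kappa_k=2^{-k}\kappa,\qquad r_k=\kappa_k/A,\qquad T_k=\kappa_kr_k .$$
Then $A\kappa^2/4\le\kappa_K^2\le A\kappa^2$.

We define nested partitions $\mathcal R_0,\dots,\mathcal R_K$ of $\Omega$ into convex regions, ignoring regions of volume zero. Each region $R$ carries a slope $a_R$. Start with $\mathcal R_0=\{\Omega\}$ and $a_\Omega=0$. At later levels, let $a_R$ be the value of $\gamma_1$ at the centroid of $R$. For $R\in\mathcal R_k$, consider the linear forms
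$$\ell_{R,0}=u-a_R\cdot p,\qquad \ell_{R,i}=\ell_{R,0}-\kappa_kp_i\quad(1\le i\le d).$$
If $k<K$, cut $R$ by the hyperplanes $\ell_{R,i}=T_k(m+U_{R,i,m})$, for $0\le i\le d$ and $m\in\mathbf Z$. Here the $U_{R,i,m}$ are independent and uniform on $[0,1]$.

Each of these forms varies by at most $2T_k$ on a child of $R$, so the children have diameter $O(r_k)$. Consequently,
$$|\gamma_1-a_R|\lesssim\kappa_k\quad\text{on each }R\in\mathcal R_k.\tag{A.4}$$
If $k\ge1$, the forms of $R$ differ in slope by $O(\kappa_k)$ from those of its parent. They therefore vary by $O(T_k)$ on $R$, and $R$ has $O(1)$ children. Since $T_0\ge\kappa^2$ and $K\lesssim\log(1/\kappa)$, the number $N$ of regions in $\mathcal R_K$ is at most $\kappa^{-C}$.

Order the children of each region lexicographically by their slab indices. This induces a lexicographic order on $\mathcal R_K$. On its $i$th member $R$, put $w=i+c_0\ell_{R,0}$, where the constant $c_0>0$ makes the second term at most $1/3$ in absolute value. Then $|w|\le N+1$, and the distributional derivative $\mu=\partial_uw$ is a measure with $\mu\ge c_0\,dp\,du$.

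Fix $R\in\mathcal R_k$ and $|x|\le1$. By (A.4), every form belonging to $R$ or to a descendant of $R$ is nondecreasing in the direction $(x,\ a_R\cdot x+C\kappa_k)$. By the lexicographic construction, $w$ is nondecreasing in this direction on $R$. Letting $x$ range over the signed coordinate vectors gives, as measures,
$$|\nabla_pw+a_R\mu|\lesssim\kappa_k\,\mu\quad\text{in the interior of }R.\tag{A.5}$$

*Step 3: Smooth the ranking.*

Let $h=M\kappa$, where $M\ge1$ is a constant chosen below, and assume $A\le M^{-4}$. In Steps 3 and 4, we use the coordinates $(p/h,u/h^2)$ and divide all slopes by $h$. This leaves $S$ unchanged. The implicit constants in these two steps do not depend on $M$.

Let $L=C_0\log(1/\kappa)$ and $\langle z\rangle=(1+|z|^2)^{1/2}$. Put $G(z)=\exp(-\langle z\rangle)\,\chi(\langle z\rangle-L)$, where $\chi$ is a smooth cutoff equal to one on $(-\infty,0]$ and to zero on $[1,\infty)$. Every derivative $\partial G$ of order at most three satisfies
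$$|\partial G|\lesssim G+\exp(-L)\,1\{|z|\le L+1\}.$$
The $\mu$-mass of a ball of radius $L+1$ is $O(NL^d)$, while $G*\mu\gtrsim h^2$. For $C_0$ large, we therefore have
$$|\partial G|*\mu\lesssim G*\mu.\tag{A.6}$$
Define $W=G*w$ and $\gamma_2=-\nabla_pW/W_u$. Since $W_u=G*\mu>0$, the field $\gamma_2$ is integrable.

Let $\mathcal J$ be the set of lattice points within sup-distance $3$ of $\Omega_1$. For $j\in\mathcal J$, let $B_j$ be the open ball of radius $2L$ about $j$, which lies in $\Omega$ when $\kappa$ is small. Let $k$ be the deepest level at which $B_j$ lies in a single region $R$, and put $\bar\kappa_j=\kappa_k$.

Within distance $L/2$ of $j$, results (A.5) and (A.6) give
$$|\partial W_u|\lesssim W_u,\qquad|\partial(\nabla_pW+a_RW_u)|\lesssim(\bar\kappa_j/h)\,W_u$$
for derivatives of orders zero to three. Hence $\|\gamma_2-a_R\|_{C^3}\lesssim\bar\kappa_j/h$ there. The first two derivatives of $\gamma_1$ in the present coordinates are $O(A+h)$, and $A+h\lesssim\sqrt A/M\lesssim\bar\kappa_j/h$. Together with (A.4), this yields
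$$\|\gamma_2-\gamma_1\|_{C^2}\lesssim\bar\kappa_j/h\le1/M,\qquad\|\gamma_2\|_{C^3}\lesssim1/M\tag{A.7}$$
within distance $L/2$ of $j$.

*Step 4: Correct the mean exactly.*

On the cube $D_j=j+[-2,2]^{d+1}$, set $W_j=(W-W(j))/W_u(j)$ and $\Psi_j(p,u)=(p,W_j(p,u))$. By Step 3, $\partial_uW_j\asymp1$, and both $\Psi_j$ and its inverse have bounded derivatives of orders one to four.

Let $\chi_j$ be lattice translates of a smooth function that form a partition of unity, with $\chi_j$ supported in $j+(-1,1)^{d+1}$. Let $\pi=9^{-(d+1)}$. Apply Lemma B.3, with a small $\epsilon$ and independently for each $j\in\mathcal J$, to
$$\beta_j=\big[\pi^{-1}\chi_j\,(\gamma_1-\gamma_2)\,\partial_uW_j\big]\circ\Psi_j^{-1}.$$
By (A.7), this is possible when $M$ is large. Call the resulting fields $\sigma_j$, and put $\eta_j=(\sigma_j\circ\Psi_j)/\partial_uW_j$. For small $\epsilon$, the field $\eta_j$ is supported in the interior of $D_j$. By (A.3), applied to the inverse chart, $\gamma_2+\eta_j$ is integrable on $D_j$ and
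$$|S(\gamma_2+\eta_j)|\lesssim\epsilon+C_\epsilon/M.$$

Give all lattice points independent uniform labels. Call $j$ *active* if its label is the largest in $j+\{-4,\dots,4\}^{d+1}$. This has probability $\pi$, and the cubes $D_j$ of active points are disjoint. Thus
$$\gamma=\gamma_2+\sum_{j\in\mathcal J\text{ active}}\eta_j$$
is integrable near $\Omega_1$. Given the partitions, its mean there is $\gamma_2+\sum_j\chi_j(\gamma_1-\gamma_2)=\gamma_1$. On the unit cube centered at $j$, only $\eta_i$ with $|i-j|_\infty\le2$ contribute. So (A.7) and Lemma B.3 give $|\gamma-\gamma_1|\le C_\epsilon\bar\kappa_j/h$ on that cube.

Now fix $\epsilon$ small, then $M$ large, and then the bound $c$ on $A$ small. From here on, constants may depend on $\epsilon$ and $M$. By Step 1, the demand $g$ associated with $\gamma$ is rational. In the original coordinates, $\delta=g-g_0-b$ satisfies
$$E[\delta(z)\mid\text{partitions}]=0,\qquad|\delta|\lesssim\bar\kappa_j\ \text{ on the }j\text{th piece of }\mathcal Z.\tag{A.8}$$
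The pieces are the images of the unit cubes. Each has volume $O(\kappa^{d+2})$, and $\#\mathcal J\lesssim\kappa^{-(d+2)}$.

*Step 5: Bound the chi-squared distance.*

Let $\Sigma(Z)=\operatorname{Var}_{P_1}(Q\mid Z)$, and define
$$\frac{dP_\delta}{dP_1}=1+\delta(Z)^\top\Sigma(Z)^{-1}\big(Q-g_{P_1}(Z)\big).$$
For small $\kappa$ this is a positive density. It preserves the law of $Z$ and gives $Q$ the conditional mean $g$, so $P_\delta\in\mathbf P_0$. Let $\delta'$ be an independent copy of $\delta$, and let $\langle\delta,\delta'\rangle=\int\delta^\top\Sigma^{-1}\delta'\,dP_1$. Then
$$1+\chi^2\big(E[P_\delta^n],P_1^n\big)=E(1+\langle\delta,\delta'\rangle)^n\le E\exp(n\langle\delta,\delta'\rangle).\tag{A.9}$$

Write $\langle\delta,\delta'\rangle=\sum_jX_j$, where $X_j$ is the integral over the $j$th piece, and condition on both sets of partitions. By (A.8), $X_j$ is centered and $|X_j|\lesssim\kappa^{d+2}\bar\kappa_j\bar\kappa_j'$. Within each residue class of $j$ modulo $13$, the $X_j$ are independent. Hölder's inequality over the classes and Hoeffding's lemma bound (A.9) by
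$$E\exp\Big(\lambda\sum_j\bar\kappa_j^2\bar\kappa_j'^{\,2}\Big),\qquad\lambda=Cn^2\kappa^{2d+4}.\tag{A.10}$$

We claim that, for nonrandom weights $0\le t_j\le c\kappa^{d-2}/L$,
$$E\exp\Big(\sum_jt_j\bar\kappa_j^2\Big)\le\exp\Big(CA\kappa^2L^2\sum_jt_j\Big).\tag{A.11}$$
For a hyperplane $H$ that cuts $R\in\mathcal R_k$, put
$$Y_H=\kappa_k^2\sum_{j:\,B_j\subset R}t_j\,1\{H\cap B_j\ne\emptyset\}.$$
By the definition of $\bar\kappa_j$, we have $\sum_jt_j\bar\kappa_j^2\le\kappa_K^2\sum_jt_j+\sum_HY_H$. Each hyperplane has bounded slope in the rescaled coordinates, so it meets $O(L\kappa^{-d})$ of the $B_j$. Hence $0\le Y_H\le1$.

In the original coordinates, each form varies by $O(L\kappa^2)$ on $B_j$. The expected number of cuts of $R$ that meet $B_j$ is therefore $O(L\kappa^2/T_k)$. Since $\kappa_k^2/T_k=A$, the variables $Y_H$ of level $k$ have total conditional mean $O(A\kappa^2L\sum_jt_j)$, given the earlier levels. They are also conditionally independent. Use $E\exp(Y)\le\exp(2EY)$ for $0\le Y\le1$, and iterate over the $K\lesssim L$ levels. This proves (A.11).

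Let $\Theta=n^2A^2\kappa^{d+6}L^4$. We may assume $\Theta$ is small, since otherwise the theorem is trivial. Apply (A.11) to (A.10) first with $t_j=\lambda\bar\kappa_j'^{\,2}$, and then with $t_j=C\lambda A\kappa^2L^2$. Both sets of weights are admissible because $\kappa\le A\le1$ and $\Theta$ is small. We obtain $1+\chi^2\le\exp(C\Theta)$. The total variation distance between $E[P_\delta^n]$ and $P_1^n$ is therefore $O(\sqrt\Theta)$, as required. $\blacksquare$

## Appendix B: More Proofs and Auxiliary Results

**Proof of Proposition 3.1:** Let $g$ be rational and $\gamma=v\cdot g$. If $\gamma(z)<t$ and $z'=z+\epsilon(v,t)$ with $\epsilon>0$, then $z\prec z'$. The reverse relation is impossible, so $\gamma(z')\le t$. Thus $(\partial_v+t\partial_y)1\{\gamma<t\}\ge0$ as a distribution, for almost every $t$. Integrating over $t$ in an interval containing the range of $\gamma$ gives
$$\partial_v\gamma+\partial_y(\gamma^2/2)\le0 .$$
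This is a weak form of negativity; compare Dette, Hoderlein and Neumeyer (2016). For $f$, the same expression equals $v^\top S(f)v\ge\rho$ on $\mathcal Z_0$.

Let $\delta=g-f$, and fix a ball $D$ whose double lies in $\mathcal Z_0$. Testing both inequalities against a smooth probability density $\chi$ supported in $D$ gives
$$\int(v\cdot\delta)\big(\partial_v\chi+(v\cdot f)\partial_y\chi\big)\,dz+C\int_D|\delta|^2dz\ge\rho .$$
Since $\delta$ is bounded, multiplying the conclusion of Lemma B.2 by $J$ and integrating over $J$ gives $\int_D|\delta|^2\lesssim h^2+\mathcal E$.

Take $h=c\sqrt\rho$. Under the null, either the first integral or $\mathcal E$ is at least $\tau\asymp\rho$. Both vanish under $P_1$. Because the density of $Z$ is known, the first integral has an unbiased estimator with variance $O(1/n)$. Reject when this estimator and $T$ are both at most $\tau/2$. Chebyshev's inequality and (A.2) complete the proof. $\blacksquare$

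**Proof of Proposition 3.2:** We use Step 1 of the proof of Theorem 3.3. Fix a nonzero $\zeta\in C_c^\infty(0,1)$ and a small $\eta>0$, and put
$$F(p,t)=\eta\,(p_1\zeta(t)+p_2\zeta'(t)),\qquad H=-\frac{\nabla_pF}{1+F_t}.$$
Expanding in $\eta$ gives, in $C^1(\mathcal P)$,
$$\bar H(p)\equiv\int H(p,t)\,dt=\text{constant}+\eta^2\|\zeta'\|_2^2\,(-p_2,p_1,0,\dots,0)^\top+O(\eta^3).$$
So $\partial_p\bar H$ is asymmetric. Let $b(p,e(p,u))=e_u\bar H(p)/3$, cut off smoothly away from $\mathcal Z$. By (A.3), $b$ is a direction as in Theorem 3.2.

Let $t_j$ be independent and uniform on $[j,j+1]$, for $j\in\mathbf Z$. Give each $j$ an independent uniform label, and call it active if its label exceeds those of both neighbors. The field
$$\gamma(p,u)=\rho\sum_{j\text{ active}}H(p,\,u/\rho-t_j)$$
has disjointly supported terms. It is integrable, its mean is $\rho\bar H/3$, and it satisfies $|\gamma|+|S(\gamma)|\lesssim\rho$ and $\|\gamma\|_{C^1}\lesssim\eta$. The associated demand is thus rational, has mean $g_0+\rho b$, and is within $\epsilon$ of $g_0$ in $C^1$ for small $\eta$.

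In (A.9), split $\langle\delta,\delta'\rangle$ over $O(1/\rho)$ layers of thickness $\rho$ in $u$. The terms are centered, are $O(\rho^3)$, and have a bounded range of dependence. As in Step 5, $1+\chi^2\le\exp(Cn^2\rho^5)$. $\blacksquare$

In the next two lemmas, $P\in\mathbf P_0$ has rational demand $g$, and $\delta=g-f$ with $\|f\|_{C^2}\lesssim1$. The ball $D$ has radius $r\le1$, and its double $2D$ lies in $\mathcal Z$.

**Lemma B.1.** *If an entry of $S(f)-S(f)^\top$ is at least $A>0$ in absolute value throughout $D$, then*
$$|\{z\in D:\ |\delta(z)|\ge cAr\}|\gtrsim Ar^{d+1}.$$

**Proof:** Relabel the goods so that $\omega=S_{21}(f)-S_{12}(f)\ge A$ on $D$. Note that $A\lesssim1$. Let $l$ be a small multiple of $r$, and start from a point $z\in\frac12D$. Raise $p_1$ by $a_1$ and then $p_2$ by $a_2$, where $a_1,a_2\in[0,l]$, compensating income according to $dy=f\cdot dp$. Call the final income $Y(a_1,a_2)$.

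The function $\Gamma=\partial_{a_1}Y-f_1$ vanishes at $a_2=0$ and solves
$$\partial_{a_2}\Gamma=\omega+(\partial_yf_2)\,\Gamma .$$
Hence $\Gamma(a_1,l)\ge Al/2\equiv4\eta$.

Traverse the closed loop $(0,0)\to(0,l)\to(l,l)\to(l,0)\to(0,0)$ on the surface $Y$ at unit speed in prices. The quantity $\dot y-f\cdot\dot p$ is at least $4\eta$ on the second side and is zero on the others. Add to $y$ a piecewise linear function that starts at zero and has slope $-3\eta$ on the second side and $\eta$ on the others. The loop remains closed and inside $D$. Since $l$ is small, it now satisfies $\dot y-f\cdot\dot p\ge\eta/2$ throughout.

Divide each side into $\lceil C/A\rceil$ equal steps. Their length is a small multiple of $\eta$, so consecutive vertices satisfy
$$y_{j+1}-y_j\ge f(z_j)\cdot(p_{j+1}-p_j)+\tfrac14\eta\,|p_{j+1}-p_j| .$$
If $|\delta|<\eta/4$ at every vertex, the vertices form a cycle of (A.1). So at least one of the $O(1/A)$ vertices lies in $N=\{z\in D:|\delta|\ge\eta/4\}$.

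The map from the starting point to the $j$th vertex translates prices, and its derivative in income lies in $[1/2,2]$. The preimage of $N$ under this map has volume at most $2|N|$. Summing over $j$ gives $|\frac12D|\lesssim|N|/A$. $\blacksquare$

**Lemma B.2.** *If $Ch\le J\le cr$, then the cells $V\subset2D$ with $|m_V|\ge cJh^{d+2}$ have total volume at least $c\,|\{z\in D:|\delta(z)|\ge J\}|$.*

**Proof:** Fix $z\in D$ with $|\delta(z)|\ge J$, and let $v=-\delta(z)/|\delta(z)|$. For another budget $z'$, write $x=p'-p$ and $t=y'-y-f(z)\cdot x$. For a small constant $\epsilon$, define
$$N(z)=\{z':|x|\le J,\ |t|\le J^2\},$$
$$N_0(z)=\{z':|x-\epsilon Jv|\le\epsilon J/4,\ -\epsilon J^2/2\le t\le-\epsilon J^2/4\}\subset N(z).$$
On $N_0(z)$ we have $\delta(z)\cdot x\le-3\epsilon J^2/4<t$, so $z\prec z'$. The reverse relation fails, which means that $g(z')\cdot x\le y'-y$. Therefore
$$\delta(z')\cdot x\le t+(f(z)-f(z'))\cdot x\le-\epsilon J^2/4+C\epsilon^2J^2\le-\epsilon J^2/8 .$$

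For a cell $V\subset N_0(z)$, the integral of the left side over $V$ with respect to $P$ is $(p_V-p,\,h)\cdot m_V$. Since $|(p_V-p,h)|\lesssim J$, it follows that $|m_V|\gtrsim Jh^{d+2}$. On a cell meeting $N_0(z)$, the variable $x$ varies by $O(h)$ and $t$ varies by $O(hJ)$. As $J\ge Ch$, the cells contained in $N_0(z)$ have total volume $\gtrsim J^{d+2}$.

Choose a maximal collection of such points $z$ with disjoint sets $N(z)$, and let $k$ be their number. If $N(z')$ meets $N(z)$, then $|x|\lesssim J$ and $|t|\lesssim J^2$, because $f$ is Lipschitz. By maximality, $|\{z\in D:|\delta|\ge J\}|\lesssim kJ^{d+2}$. The cells found above have total volume $\gtrsim kJ^{d+2}$. $\blacksquare$

The last lemma says that every small field is an exact average of integrable fields, with control of their supports.

**Lemma B.3.** *For each $\epsilon\in(0,1)$ there are $c_\epsilon,C_\epsilon>0$ with the following property. Let $\beta:\mathbf R^{d+1}\to\mathbf R^d$ have compact support and $a=\|\beta\|_{C^2}\le c_\epsilon$. Then there is a random integrable field $\sigma$, supported within distance $\epsilon$ of the support of $\beta$, such that*
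$$E\sigma(z)=\beta(z)\ \text{ for all }z,\qquad|\sigma|\le C_\epsilon a,\qquad|S(\sigma)|\le\epsilon .$$

**Proof:** Constants may depend on $\epsilon$, and we may assume $a>0$.

*Step 1: Construct integrable fields with nonzero integral.* Let $\chi\ne0$ be smooth, even in each coordinate, and supported in $(-\frac12,\frac12)^{d+1}$. Put
$$F=\eta\,\chi\,\sin(N(p_1+u)),\qquad H=-\frac{\nabla_pF}{1+F_u}.$$
For small $\eta$, the field $H$ is integrable and satisfies $H(-z)=H(z)$. Moreover,
$$\int H=\int\frac{F_u\nabla_pF}{1+F_u}.$$
Coordinates $2,\dots,d$ of this integral vanish by symmetry. The first is $\int F_uF_{p_1}+O(\eta^3)$. It equals some $m>0$ if we take $N$ large and then $\eta$ small. We can also ensure that $|H|\le1$ and $|S(H)|\le\epsilon$. Permuting and reflecting the price coordinates gives such a field $H_v$, with $\int H_v=mv$, for each of the $2d$ signed coordinate vectors $v$.

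*Step 2: Scatter these fields at one scale.* Let $0<h\le1$, and let $q_v\ge0$ be compactly supported functions with $\sum_vq_v\le1$. Shift the lattice $h\mathbf Z^d\times h^2\mathbf Z$ uniformly at random. At each lattice point $\bar z=(\bar p,\bar u)$, place the field
$$hH_v\big((p-\bar p)/h,\ (u-\bar u)/h^2\big)$$
with probability $q_v(\bar z)$, and place nothing with the remaining probability. The supports are disjoint. So the sum is integrable, is bounded by $h$, and has $|S|\le\epsilon$. Its mean is $mh\sum_vT_{v,h}q_v$, where
$$T_{v,h}q(p,u)=m^{-1}\int q(p-hp',\,u-h^2u')\,H_v(p',u')\,dp'du' .$$
Because $H_v$ is even,
$$\|T_{v,h}q-vq\|_\infty\le Ch^2\|q\|_{C^2},\qquad\|T_{v,h}q\|_{C^2}\le C\|q\|_{C^2}.\tag{B.1}$$

*Step 3: Remove the error at successively finer scales.* Let $h_j=h_0\theta^j$, where $h_0=2da/m$ and $\theta\le1/2$ is chosen below. Let $O_j$ be the closed neighborhood of radius $\epsilon(1-2^{-j})$ of the support of $\beta$. Choose cutoffs $0\le\zeta_j\le1$ that equal one on $O_j$, are supported within $\epsilon2^{-j-2}$ of it, and satisfy $\|\zeta_j\|_{C^2}\le C4^j$. Starting from $\beta_0=\beta$, define
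$$q_{v,j}=\tfrac12\big(\|\beta_j\|_\infty\zeta_j+v\cdot\beta_j\big),\qquad\beta_{j+1}=\beta_j-\sum_vT_{v,h_j}q_{v,j}.$$
For small $a$, induction shows that $\beta_j$ is supported in $O_j$. Hence $q_{v,j}\ge0$. Also $\sum_vvq_{v,j}=\beta_j$ and $\sum_vq_{v,j}\le d\|\beta_j\|_\infty$.

Let $N_j=\|\beta_j\|_{C^2}+4^j\|\beta_j\|_\infty$. By (B.1) and $h_j\le2^{-j}$,
$$\|\beta_{j+1}\|_\infty\le Ch_j^2N_j,\qquad N_{j+1}\le C_1N_j,$$
where $C_1\ge1$ does not depend on $\theta$. Set $\theta=1/(2C_1)$. Then $\beta_j\to0$ uniformly, and
$$\frac{2^{j+1}}{mh_j}\sum_vq_{v,j}\le1\quad\text{for all }j .$$
For $j=0$ this follows from the choice of $h_0$. For $j\ge1$, the left side is at most $Cah_0\theta^{-2}$, which is at most one for small $a$.

Finally, draw $j\ge0$ with probability $2^{-j-1}$. Apply Step 2 at scale $h_j$ with the probabilities $2^{j+1}q_{v,j}/(mh_j)$. The resulting field has the required support and bounds, and its mean is $\sum_j(\beta_j-\beta_{j+1})=\beta$. $\blacksquare$
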